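# The Helfrich flow: convergence beyond the energy threshold, and its sharpness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schlierf proved that the Helfrich flow of spheres with positive spontaneous curvature converges below an explicit energy threshold. We extend this to tori without symmetry, and to classes of spheres above the threshold, for which we also identify the limit. We then show that his threshold is optimal for all parameter values: embedded spheres with arbitrarily small excess energy can become singular in finite time. The construction also gives finite-time singularities of the Willmore flow.

## 1. Introduction

Let $f:\Sigma\to\mathbb R^3$ be a smooth immersion of a closed connected oriented surface. Its unit normal $n$ is chosen so that the initial signed volume is nonnegative, so $n$ is outward for embeddings. We write $H$ for the mean curvature ($H=2/R$ on a round sphere $S_R$ of radius $R$), $K$ for the Gauss curvature, $A^\circ$ for the trace-free second fundamental form, $\mathcal A$ for the area, and $W=\frac14\int H^2$ for the Willmore energy.

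For $c\in\mathbb R$ and $\lambda\ge0$ put $\mu=\lambda+c^2/2$ and
$$E=\frac14\int(H-c)^2+\frac\lambda2\mathcal A=W-\frac c2\int H+\frac\mu2\mathcal A .$$
The Helfrich flow is the maximal smooth solution, on $[0,T)$, of
$$\partial_tf=vn,\qquad v=\Delta H+|A^\circ|^2H+2cK-\mu H,\qquad f(0)=f_0. \tag{1}$$
It satisfies $\dot E=-\frac12\int v^2$ and $\dot{\mathcal A}=\int Hv$. Dividing lengths by $R$ and time by $R^4$ replaces $(c,\lambda)$ by $(Rc,R^2\lambda)$. The case $c=\lambda=0$ is the Willmore flow. For $c>0$ set $\theta=c^2/(c^2+2\lambda)\in(0,1]$. Then
$$E=(1-\theta)W+\frac\theta4\int(H-c/\theta)^2. \tag{2}$$

The flow *converges* if $T=\infty$ and, after reparametrization, $f(t)$ tends smoothly to an immersion with $v=0$. It *shrinks to a round point* if $T<\infty$, $\mathcal A\to0$, $W\to4\pi$, and rescalings along a sequence $t_j\nearrow T$ tend smoothly to a round sphere.

### Previous results

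To my knowledge, the best results for (1) with $c\ne0$ are those of Schlierf [S, Theorems 1.2 and 1.1]. Both concern spheres.

* If $c>0$ and $E(f_0)\le 8\pi(1-\theta)$, the flow converges. The limit is not identified. For $\lambda=0$ only the stationary round sphere is admitted.
* If $c<0$ and $\int|A^\circ|^2\le\bar\alpha\exp\big(-C(E(f_0)^2-16\pi^2)\big)$ initially, with universal $C,\bar\alpha$, the flow shrinks to a round point.

For $c=0<\lambda$ see [MW, B2]. Rupp, Scharrer and Schlierf [RSS] treat the area- and volume-preserving flow, for spheres and axisymmetric tori.

The Willmore flow of spheres converges if $W(f_0)\le8\pi$ [KS2]. Blatt [B1] found self-intersecting spheres just above $8\pi$ that become singular in finite *or infinite* time. Finite-time singularities were predicted numerically [MS]. Mäder-Baumdicker and Seidel [MBS] list their existence as open, and also conjecture that "avoidable" singularities occur at energy at most $12\pi$.

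### New results

**Theorem A.** There are a universal $\varepsilon_0>0$ and, for each $\delta>0$, a number $\eta(\delta)>0$ such that the following holds. Let $c>0$ and $\lambda\ge0$. The flow converges in each of these cases:

* **(a)** $E(f_0)\le8\pi(1-\theta)$ and, if $\Sigma$ has positive genus, also $E(f_0)\le2\pi^2-4\pi\theta$;
* **(b)** $\Sigma=\mathbb S^2$ and $W(f_0)\le4\pi+\varepsilon_0$;
* **(c)** $\Sigma=\mathbb S^2$, $W(f_0)\le8\pi-\delta$ and $\mu\mathcal A(f_0)\le\eta(\delta)$.

In cases (b) and (c) the limit is a round sphere of radius $c/\mu$. The same holds for spheres in case (a) if $E(f_0)\le(8\pi-\delta)(1-\theta)$ and $16\pi\theta\le\eta(\delta)$.

If instead $c<0$ and $\lambda\ge0$, then in cases (b) and (c) the flow shrinks to a round point.

Convergence of spheres in (a) is Schlierf's theorem. Case (b) allows arbitrary area and arbitrarily large $E$, includes $\lambda=0$, and removes the exponential factor from his result for $c<0$.

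For $0<\theta\le0.48$, case (a) contains a nonempty open set of tori. Indeed, the torus of revolution with radii $\sqrt2\rho$ and $\rho=c/(2\mu)$ has $E=2\pi^2-\sqrt2\pi^2\theta$, which satisfies both inequalities strictly. I do not know whether (a) admits surfaces of genus at least two.

**Theorem B.** Let $c\ge0$, $\lambda\ge0$ and $R>0$ with $cR\le2$. For every $\varepsilon>0$ there is a smooth embedded sphere of revolution $f_0$ with
$$|E(f_0)-2E(S_R)|<\varepsilon,\qquad |W(f_0)-8\pi|<\varepsilon,$$
whose flow has $T<\varepsilon$ and satisfies $|\mathcal A(f(t))-8\pi R^2|<\varepsilon$ on $[0,T)$.

**Corollary C.**

1. For all $c>0$ and $\lambda\ge0$, the largest number $\Lambda$ such that every sphere with $E(f_0)\le\Lambda$ has a global flow is $\Lambda=8\pi(1-\theta)$. The same holds among embedded spheres.
2. The constant $8\pi$ in Theorem A(c) is optimal.
3. The Willmore flow develops finite-time singularities from embedded spheres with energy arbitrarily close to $8\pi$.

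*Proof.* For 1, take $R=c/\mu$, so that $cR=2\theta\le2$ and $E(S_R)=4\pi(1-\theta)$. For 2, take $R$ small. For 3, take $c=\lambda=0$. ∎

By [MBS], singularities arising from embedded spheres with $W\le12\pi$ are avoidable in their sense. So part 3 also proves their conjecture.

## 2. Quoted results

Surfaces with $W<8\pi$ are embedded [LY]. Willmore spheres with $W<8\pi$ are round [Br]. Surfaces of positive genus have $W\ge2\pi^2$ [MN]. We also use the following facts.

**(F1)** [S, Lemma 5.5, Proposition 5.6, Theorem 6.3.] Suppose $W$ and $\mathcal A$ are bounded along a flow. Then there are $t_j\nearrow T$, $x_j\in\mathbb R^3$ and $r_j\to r\in[0,\infty)$ such that $(f(t_j)-x_j)/r_j$ converges smoothly on compact sets to a proper immersion $\hat f$ whose second fundamental form is not identically zero. If $r=0$, then $\hat f$ is Willmore. If $r>0$, then $\hat f$ has finite area, hence is compact, and the flow converges.

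The last two cited results are stated for $c,\lambda>0$. That assumption is used only to obtain the bounds on $W$ and $\mathcal A$, which we assume instead.

**(F2)** [KS2, Lemma 5.1; S, Lemma 5.7.] Suppose closed surfaces of fixed genus with $W\le8\pi-\delta$ converge smoothly on compact sets to a proper Willmore immersion $\hat f$ whose second fundamental form is not identically zero.

* If $\hat f$ is noncompact, its inversion about a point off the surface extends to a smooth closed Willmore surface of energy $W(\hat f)+4\pi<8\pi$.
* If the genus is zero, then $\hat f$ is a round sphere and the convergence is global.

**(F3)** Put $w=\Delta H+|A^\circ|^2H$ and $D=\int|A^\circ|^2$, and let $\bar H$ be the average of $H$. For spheres $D=2W-8\pi$. If $D$ is below a universal constant, then
$$\bar H>0,\qquad\|H-\bar H\|_2^2\le CD,\qquad\|A^\circ\|_\infty^4\le CD\|w\|_2^2 .$$
These are [S, Proposition 3.1], [DM, Theorem 1.1] and [KS1, Theorem 2.9].

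**Lemma 1.** A flow of spheres converges if $W\le8\pi-\delta$ and $\mathcal A$ is bounded above and away from zero.

*Proof.* If $r=0$ in (F1), then (F2) gives $\mathcal A(f(t_j))=O(r_j^2)\to0$. Hence $r>0$. ∎

## 3. Proof of Theorem A

### 3.1. Case (a)

By [S] we may assume positive genus. Unless $f_0$ is stationary, both inequalities become strict at positive times, which forces $\theta<1$. Then $\mathcal A\le2E/\lambda$, and (2) keeps $W$ uniformly below $8\pi$. It suffices to exclude $r=0$ in (F1).

If $r=0$, then $W(\hat f)\ge2\pi^2-4\pi$. For compact $\hat f$ this holds because $\hat f$ has the genus of $\Sigma$. Otherwise the closed surface in (F2) is not round, since $\hat f$ is not a plane. It therefore has positive genus and energy at least $2\pi^2$.

Rescaling replaces $c/\theta$ in (2) by $r_jc/\theta\to0$. Fatou's lemma gives
$$\lim_{t\nearrow T}E\ge(1-\theta)2\pi^2+\theta W(\hat f)\ge2\pi^2-4\pi\theta,$$
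a contradiction.

### 3.2. Case (b)

The key point is that near round spheres $W$ itself decreases, at every scale and for all parameters. Write
$$N=\int|\nabla A^\circ|^2,\qquad Y=\int w^2,\qquad X=-\int wH .$$

**Lemma 2.** For a sphere with $D$ below a universal constant, and $R=2/\bar H$,
$$\tfrac95N\le X\le2N,\qquad\Big|\int wK\Big|\le\tfrac45\sqrt{NY},\qquad D\le R^2N\le R^4Y,$$
$$2\pi R^2\le\mathcal A\le8\pi R^2,\qquad\int HK\ge\frac{4\pi}R-\sqrt N .$$

*Proof.* Assume $D>0$ and scale so that $R=1$. Below, $o(1)$ tends to zero uniformly as $D\to0$. Put $u=H-2$, $q=|A^\circ|^2$ and $b^2=u^2+q$. By (F3), $\|b\|_2^2\le CD$, and so $\mathcal A=W-\frac14\|u\|_2^2=4\pi+o(1)$.

The Codazzi equation reads $\nabla H=2\operatorname{div}A^\circ$. The Michael–Simon inequality applied to $b^2$ therefore gives
$$\|b\|_4^4\le CD\big(N+\|Hb\|_2^2\big)\le CD\big(N+D+\|b\|_4^4\big).$$
Hence
$$\|b\|_4^4\le CD(N+D),\qquad\|b\|_3^3\le CD\sqrt{N+D}. \tag{3}$$
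The integrated Simons identity is
$$G:=\int|\nabla H|^2=2N+\int H^2q-2\int q^2 .$$
By (3), $G=2N+4D+o(1)(N+D)$. Codazzi also gives $G\le4N$. Thus
$$D\le(\tfrac12+o(1))N,\qquad X=G-\int H^2q=2N-2\int q^2=(2-o(1))N .$$

Next, $G=-2\int\langle A^\circ,(\nabla^2H)^\circ\rangle$. Bochner's formula and $K\ge-q/2$ give
$$G^2\le4D\Big(\tfrac12\|\Delta H\|_2^2-\int K|\nabla H|^2\Big)\le2D\|\Delta H\|_2^2+DG^2+D\|q\|_\infty^2 .$$
By (F3), $\|q\|_\infty^2\le CDY$, and so $\|\Delta H\|_2\le(1+o(1))\sqrt Y$. Therefore $G^2\le(2+o(1))DY$. Since $(2N+4D)^2\ge32ND$, we obtain
$$Y\ge(16-o(1))N .$$

Now use $K=H-1+u^2/4-q/2$ and $\int w=\int qH=2D+o(1)N$. Together with (3), these give
$$\Big|\int wK\Big|\le X+2D+o(1)\sqrt{NY}\le3N+o(1)\sqrt{NY}\le(\tfrac34+o(1))\sqrt{NY}.$$
Finally, $\int HK=8\pi+\int uK$, and $|\int uK|\le C\int(b+b^3)\le o(1)(1+\sqrt N)$. ∎

Choose $\varepsilon_0<\pi$ so that Lemma 2 and (F3) apply whenever $D\le4\varepsilon_0$. In that range, since $c^2\le2\mu$,
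$$-\dot D=\int wv=Y+2c\int wK+\mu X\ge Y-\tfrac45(Y+c^2N)+\tfrac95\mu N\ge\tfrac15Y. \tag{4}$$
So $W\le4\pi+\varepsilon_0$ is preserved. The surfaces stay embedded, with $n$ outward and $\int H>0$.

Suppose $c<0$. By [S, Proposition 5.8], a flow of spheres with $\int H\ge0$ and $\sup W<8\pi$ shrinks to a round point, and we are done.

Suppose $c>0$. The inequality $\frac\mu2\mathcal A\le E(f_0)+c\sqrt{W\mathcal A}$ bounds the area from above. Lemma 2 gives
$$\dot{\mathcal A}=-X+2c\int HK-4\mu W\ge-3N+\frac{8\pi c}R-C\mu .$$
Hence there is $\mathcal A_1=\mathcal A_1(c,\mu)>0$ such that, whenever $\mathcal A\le\mathcal A_1$,
$$\frac d{dt}\log\mathcal A\ge-\frac{3N}{\mathcal A}\ge-CY .$$
By (4), $\int_0^TY\,dt\le10\varepsilon_0$, so the area is bounded away from zero. Lemma 1 gives convergence. Also $\dot D\le-D/(5R^4)$ with $R$ bounded, so the limit is round. The only stationary round sphere has radius $c/\mu$.

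### 3.3. Case (c)

We may assume $\delta\le\varepsilon_0$.

**Lemma 3.** There is $\gamma=\gamma(\delta)>0$ such that, for all $c\in\mathbb R$ and $\lambda\geq0$, every sphere with
$$4\pi+\delta/2\le W\le8\pi-\delta/2,\qquad\mu\mathcal A\le\gamma \tag{5}$$
satisfies $\mathcal A\|v\|_2\ge\gamma$.

*Proof.* Otherwise there are spheres $f_j$ in this range of $W$ with $\mu_j\mathcal A_j\to0$ and $\mathcal A_j\|v_j\|_2\to0$. These quantities are scale invariant. Normalize so that the norm of the second fundamental form has maximum $1$, attained at the origin. Then $\mathcal A_j\ge8\pi$, so $\mu_j$, $c_j$ and $\|v_j\|_2$ tend to zero.

The surfaces are locally uniform $C^{1,1}$ graphs, and the monotonicity formula bounds their area ratios. By (1), $\Delta H_j$ is locally bounded in $L^2$. Thus $H_j$ is locally bounded in $W^{2,2}\subset C^{0,1/2}$, and the graphs are bounded in $C^{2,1/2}$. A subsequence converges in $C^2_{\rm loc}$ to a proper immersion $\hat f$ with nonzero second fundamental form at the origin. It solves the Willmore equation, and is smooth by elliptic regularity.

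Use a cutoff to make $f_j$ coincide with $\hat f$ in balls whose radii tend to infinity sufficiently slowly. This changes $W(f_j)$ by $o(1)$ and makes the convergence locally smooth. Then (F2) gives $W(f_j)\to4\pi$, a contradiction. ∎

Decrease $\gamma$ so that (5) implies $|E-W|\le|c|\sqrt{W\mathcal A}+\mu\mathcal A/2\le\delta/8$. As long as the flow satisfies (5), we have $W\le8\pi-3\delta/4$ and
$$\Big|\frac d{dt}\log\mathcal A\Big|\le\frac{C\|v\|_2}{\mathcal A}\le\frac C\gamma\|v\|_2^2=-\frac{2C}\gamma\dot E .$$
So $\mathcal A/\mathcal A(f_0)\in[1/L,L]$ for some $L=L(\delta)$. Put $\eta=\gamma/(2L)$.

A flow starting in (5) can then leave that region only through $W=4\pi+\delta/2$. If it never left, it would converge by Lemma 1, contradicting Lemma 3. Hence every flow in case (c) reaches case (b), and it does so through embeddings.

Finally, let $f_0$ be a sphere with $E(f_0)\le(8\pi-\delta)(1-\theta)$ and $16\pi\theta\le\eta$. We may take $\eta<16\pi$, so that $\theta<1$. The limit has $W\le8\pi-\delta$ by (2). It is critical under dilations, so $\mu\mathcal A=\frac c2\int H\le c\sqrt{W\mathcal A}$. Therefore $\mu\mathcal A\le2\theta W\le\eta$. Case (c), applied to this stationary surface, shows that it is round. ∎

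## 4. Proof of Theorem B

We join two spheres by a catenoid of size $\ell^2/|\log\ell|$ and perturb them at scale $\ell$. As $\ell\to0$ the neck exerts no force, so each rescaled sheet follows the free biharmonic heat flow. That flow does not preserve positivity, and we arrange for it to push the sheets through each other at the neck. This is impossible while the neck exists.

Scale so that $R=1$ and $0\le c\le2$. Throughout, $\ell$ is small, and constants are independent of $\ell$ and of time.

### 4.1. The initial surfaces

Let $k_\tau$ be the radial Schwartz function on $\mathbb R^2$ with Fourier transform $e^{-\tau|\xi|^4}$. Then $\int k_\tau=1$ and $\int|x|^2k_\tau=0$. So $\Theta_\tau(\rho)=\int_{|x|>\rho}k_\tau$ satisfies $\Theta_\tau(0)=1$ and $\int_0^\infty\rho\,\Theta_\tau\,d\rho=0$, and must be negative somewhere. By scaling, fix $\tau_0>0$ with $\Theta_{\tau_0}(3/2)<0$.

Choose a smooth $p\ge0$ with $p=0$ on $[0,1]$ and $p(\rho)=\rho$ for $\rho\ge2$. Put $U_0(x)=1+\int_0^{|x|}p$. By adding to $p$ a large bump near $3/2$, we arrange that
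$$(k_{\tau_0}*U_0)(0)=1+\int_0^\infty p\,\Theta_{\tau_0}\,d\rho<0. \tag{6}$$

Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $a_0=\ell^2/|\log\ell|$. Define a curve in the $(r,z)$-plane, starting at $(a_0,0)$, by
$$\frac{dz}{dr}=\tan\phi,\qquad\sin\phi=\frac{a_0}r\chi(r/\ell)+\ell\,p(r/\ell),\qquad\phi\in[0,\pi/2].$$
For $r\le\ell$ it is the catenary $z=a_0\operatorname{arcosh}(r/a_0)$. For $r\ge2\ell$ it lies on a unit circle centred on the $z$-axis, and we continue along this circle to its top. Rotating about the axis and reflecting in $z=0$ gives a smooth embedded sphere $f_0^\ell$.

The nonspherical part has area $O(\ell^2)$, and $H=r^{-1}\partial_r(r\sin\phi)$ is bounded there. Hence $W$, $\mathcal A$ and $\int H$ are within $O(\ell^2)$ of their values for two unit spheres. Since $\ell^{-2}a_0\operatorname{arcosh}(\ell\rho/a_0)\to1$, we also have
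$$\ell^{-2}z(\ell\rho)\to U_0(\rho)\quad\text{locally uniformly for }\rho>0. \tag{7}$$

Along the flow $W\le2E(f_0^\ell)+2\mathcal A$, so $|\dot{\mathcal A}|\le C(1+\mathcal A)\|v\|_2$. Also $\int_0^t\|v\|_2\le\sqrt{2tE(f_0^\ell)}$. Therefore
$$|\mathcal A(f(t))-8\pi|\le C\ell^2\qquad\text{for }t\le\tau_0\ell^4,\ t<T. \tag{8}$$

It remains to prove that $T\le\tau_0\ell^4$ for small $\ell$. **Suppose instead that the flows are smooth on $[0,\tau_0\ell^4]$ for a sequence $\ell\to0$.** Write $\tau=t/\ell^4$.

### 4.2. An energy inequality

By uniqueness the symmetries are preserved. The half that was initially in $z\ge0$ is generated by an immersed curve $(r,z)$ running from the waist $(a(t),0)$ to the axis. Before the endpoint $r>0$, since $f(t)$ is an immersion. By symmetry and continuity in time, the tangent angle $\phi$ equals $\pi/2$ at the waist and $\pi$ on the axis. We do not assume that the surface stays embedded.

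Use the conformal coordinate $s\in[0,\infty)$, defined by $ds=d(\text{arclength})/r$. With $'=\partial_s$,
$$r'=r\cos\phi,\quad z'=r\sin\phi,\quad rH=\phi'+\sin\phi,\quad r^2K=\phi'\sin\phi,\quad r^2\Delta H=H''.$$
In particular,
$$(r\sin\phi)'=r^2H\cos\phi. \tag{9}$$
Put $g=H-c$ and $B(\tau)=\ell\|rv\|_{L^2(0,\infty)}$. Norms along the curve are taken with respect to $ds$.

**Lemma 4.** For all $s\ge0$ and $\tau\le\tau_0$,
$$\int_0^s(rg)^2+\ell^2\int_0^\tau B^2\le C\big(\ell^2+\phi(s,\tau)^2\big). \tag{10}$$

*Proof.* Let $\kappa=c/2\in[0,1]$ and
$$\tilde E=\frac14\int\big[(1-\kappa)H^2+\kappa(H-2)^2\big]=E+(\kappa-\mu/2)\mathcal A .$$
The energy identity, the initial estimates and (8) give
$$\tfrac12\tilde E+\pi\ell^2\int_0^\tau B^2\le4\pi(1-\kappa)+C\ell^2 .$$
On $[0,s]$ the bracket is at least $g^2$, by convexity. On $[s,\infty)$ it is at least $4(1-\kappa)K$. The total Gauss curvature of the latter part is $2\pi(1+\cos\phi(s))\ge4\pi-\pi\phi(s)^2$. Thus
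$$\tfrac12\tilde E\ge\frac\pi2\int_0^s(rg)^2+4\pi(1-\kappa)-\pi\phi(s)^2 .$$
Combining the two inequalities proves (10). ∎

We use the following observation twice.

> $(*)$ Let $y>0$ be continuous on an interval, with $|y(s)-y(\sigma)|\le C_0\sqrt{s-\sigma}\,\max_{[\sigma,s]}y$ whenever $0\le s-\sigma\le1$. Then $y(s)\le Ce^{C|s-\sigma|}y(\sigma)$ for all $s,\sigma$, where $C=C(C_0)$.

Indeed, $\max y\le2\min y$ on every interval of length at most $\min\{1,(2C_0)^{-2}\}$.

We have $|r'|\le r$ and $|\phi'|\le|rg|+2r+|\phi|$. So by (10), $(*)$ applies at every time to $y=\ell+r+|\phi|$:
$$y(s)\le Ce^{C|s-\sigma|}y(\sigma)\qquad\text{for all }s,\sigma\ge0. \tag{11}$$

### 4.3. Control of the neck

Call a time *good* if there is $s_*$ such that
$$r\le\ell\text{ on }[0,s_*],\qquad r(s_*)=\ell,\qquad|\phi(s_*)|\le\sqrt\ell .$$
At a good time put $d=\ell+|\phi(s_*)|$.

**Lemma 5.** Fix $S\ge2$ and put $I=[0,s_*+S]$. For small $\ell$, the following hold at every good time, with constants depending on $S$:

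1. $s_*\ge\frac12|\log\ell|-C$, and $\cos\phi\ge\frac12$ on $[1,s_*+S]$;
2. $r(\sigma)\le Ce^{-(s-\sigma)/2}r(s)$ for $\sigma\le s$ in $I$;
3. $|\phi|\le Cd$ on $[s_*-S,s_*+S]$;
4. $\|rg\|_{L^2(I)}+\|rH\|_{L^2(I)}\le Cd$, and $\|\sin\phi\|_{L^2(I)}\le C$.

*Proof.* Item 3 follows from (11). Then (10) at $s_*+S$ gives the bound on $rg$. Also $r\le e^S\ell$ on $I$.

The catenoid angle $\phi_0=2\arctan e^{-s}$ satisfies $\phi_0'=-\sin\phi_0$ and $\cos\phi_0=\tanh s$. So $\psi=\phi-\phi_0$ satisfies
$$\psi'=-b\psi+rH,\qquad\psi(0)=0,\qquad|b-\tanh s|\le|\psi| .$$
As long as $|\psi|\le\frac12$, we have $\int_\sigma^sb\ge\frac12(s-\sigma)-\log2$, and hence
$$|\psi(s)|\le2\int_0^se^{-(s-\sigma)/2}|rH|\,d\sigma. \tag{12}$$
Since $|rH|\le|rg|+2e^S\ell$, the right side is at most $Cd\le C\sqrt\ell$. By continuity this bound holds on all of $I$.

Item 1 follows, because $e^{-s_*}\le\phi_0(s_*)\le C\sqrt\ell$ and $\tanh1>\frac12$. Item 2 follows from $(\log r)'=\cos\phi$. It gives $\|r\|_{L^2(I)}\le C\ell$, and hence the bound on $rH$. Finally, Young's convolution inequality in (12) bounds $\|\psi\|_{L^2(I)}$, and hence $\|\sin\phi\|_{L^2(I)}$. ∎

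In particular, $s_*$ is the first point where $r=\ell$, and $r'(s_*)>0$.

**Lemma 6.** For small $\ell$, every $\tau\in[0,\tau_0]$ is good. Moreover $d\le C\ell$ and $\int_0^{\tau_0}B^2\le C$.

*Proof.* The initial time is good. The good times form a closed set, by compactness of the original parameter interval of the curve. Suppose all times in $[0,\tau_1]$ are good.

Fix $\Phi\in C_c^\infty((\frac12,1))$ with $\Phi\ge0$ and $\int\Phi=1$. Define the averaged slope
$$m(\tau)=\ell^{-2}\int_0^{s_*}\Phi(r/\ell)\,z'\,ds=\ell^{-1}\int\Phi(\rho)\tan\phi\,d\rho,\qquad\rho=r/\ell .$$
The integrand is supported in $(s_*-2,s_*)$. At some point there $\tan\phi=\ell m$. So (11) gives $d\le C\ell(1+|m|)$, and then (10) gives
$$\int_0^\tau B^2\le C(1+|m(\tau)|)^2 .$$

Differentiate $m$ in a fixed parametrization and integrate by parts. Since $v=r_t\sin\phi-z_t\cos\phi$,
$$\Big|\frac{dm}{d\tau}\Big|=\ell\,\Big|\int_0^{s_*}\Phi'(r/\ell)\,rv\,ds\Big|\le CB .$$
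By Cauchy–Schwarz, $(*)$ applies to $1+|m(\tau)|$. Since $|m(0)|\le C$, we get $|m|\le C$. This proves both estimates on $[0,\tau_1]$, with constants independent of $\tau_1$.

At time $\tau_1$ we therefore have $|\phi(s_*)|<\sqrt\ell$, as well as $r'(s_*)>0$ and $r<\ell$ on $[0,s_*)$. So all nearby times are good, and the lemma follows by continuation. ∎

From now on Lemma 5 holds at all times, with $\ell$ in place of $d$.

### 4.4. The force through the neck tends to zero

We use the conservation law associated with vertical translations (compare [R] for the Willmore operator). Define
$$F=H'\cos\phi-g\sin^2\phi+(\tfrac12H^2-\mu)\,r\sin\phi. \tag{13}$$
On differentiating, the terms containing $H'$ cancel because $rH=\phi'+\sin\phi$. Using (9) and $|A^\circ|^2=\frac12H^2-2K$, we get
$$F'=r^2\cos\phi\,\big[\Delta H-2gK+(\tfrac12H^2-\mu)H\big]=r^2v\cos\phi. \tag{14}$$
By Cauchy–Schwarz and Lemma 5(2),
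$$|F(s)-F(0)|\le CB\,r(s)/\ell\qquad\text{on }I. \tag{15}$$

**Lemma 7.** For small $\ell$, $|F(0)|\le C(1+B)/|\log\ell|$ at every time.

*Proof.* Rewrite (13) as
$$g'\cos\phi-\beta g=F+\lambda r\sin\phi,\qquad\beta=\sin^2\phi-\tfrac12r(H+c)\sin\phi. \tag{16}$$
By Lemma 5, $\|\beta\|_{L^1(0,s_*)}\le C$.

*The interval $[0,1]$.* Equation (1) reads
$$g''+Pg=r^2(v+\lambda c),\qquad P=\tfrac12(rH-2\sin\phi)^2+r^2(\tfrac c2H-\lambda).$$
Here $\|P\|_{L^1(0,1)}\le C$, and the right side has $L^1(0,1)$ norm at most $C(1+B)$. Reflection symmetry gives $g'(0)=0$. By Gronwall's inequality,
$$\|g\|_{C^1[0,1]}\le C(|g(0)|+1+B).$$

Suppose $|g(0)|\ge1+B$. Then $|g|\ge|g(0)|/2$ on an interval of fixed length. Since $r\ge a/e$ on $[0,1]$, we get $a|g(0)|\le C\|rg\|_{L^2(0,1)}\le C\ell$. Thus $\beta(0)=1-\frac a2(g(0)+2c)\ge\frac12$, and (16) at $s=0$ gives $|g(0)|\le2|F(0)|+C$. So, whether or not $|g(0)|\ge1+B$,
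$$|g(1)|\le C(|F(0)|+1+B). \tag{17}$$

*The interval $[1,s_*]$.* The integrating factor $J(s)=\exp(-\int_1^s\beta/\cos\phi)$ lies between two positive constants. By (15) and (16),
$$(Jg)'=\frac J{\cos\phi}\Big(F(0)+O\big((1+B)\,r/\ell\big)\Big).$$
Since $\|rg\|_{L^2(0,s_*)}\le C\ell$, there is $s\in[s_*-1,s_*]$ with $|g(s)|\le C$. Integrate from $1$ to this point, using $\int_0^{s_*}r\le C\ell$ and (17):
$$(s_*-2)\,|F(0)|\le C(|F(0)|+1+B).$$
Lemma 5(1) lets us absorb the first term on the right, which proves the claim. ∎

### 4.5. The limit

The arc $1\le s\le s_*+S$ is a graph over $r$. On it define
$$U^\ell(\rho,\tau)=\ell^{-2}z\big|_{r=\ell\rho,\ t=\ell^4\tau}.$$
Then
$$U^\ell_\rho=\frac{\tan\phi}\ell,\qquad U^\ell_\tau=-\frac{\ell^2v}{\cos\phi},\qquad H=\frac1\rho\,\partial_\rho\Big(\rho\,\frac{\sin\phi}\ell\Big). \tag{18}$$

Any fixed interval $[\rho_0,\rho_1]\subset(0,\infty)$ corresponds to part of $[s_*-S,s_*+S]$ for a fixed $S$. So $|\phi|\le C\ell$ and $|U^\ell_\rho|\le C$ there. Lemmas 5 and 6 also give
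$$\int_0^{\tau_0}\!\!\int_{\rho_0}^{\rho_1}(U^\ell_\tau)^2\rho\,d\rho\,d\tau\le2\int_0^{\tau_0}B^2\le C,\qquad\int_{\rho_0}^{\rho_1}H^2\rho\,d\rho\le C(\rho_1).$$
The first constant is independent of both $\rho_0$ and $\rho_1$.

Averaging over $\rho$-intervals of length $h$ shows that, locally,
$$|U^\ell(\rho,\tau)-U^\ell(\rho,\tau')|\le Ch+C\sqrt{|\tau-\tau'|/h}.$$
So the $U^\ell$ are locally equicontinuous. Using (7), (15) and Lemma 7, we pass to a subsequence such that:

* $U^\ell\to U$ locally uniformly on $(0,\infty)\times[0,\tau_0]$;
* $H\rightharpoonup H_\infty$ and $F\rightharpoonup F_\infty$ weakly in $L^2_{\rm loc}$ on that set;
* $B\rightharpoonup B_\infty$ weakly in $L^2(0,\tau_0)$.

Regard the limits as radial functions on $\mathbb R^2$. Then $U(\cdot,0)=U_0$ and $U_\tau\in L^2(\mathbb R^2\times(0,\tau_0))$.

**The height at the origin is nonnegative.** By (9) and Lemma 5, $|r\sin\phi-a|\le C\ell r$ on $[0,s_*]$. Integrating $z'=r\sin\phi$ gives
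$$|z(s)-as|\le C\ell\,r(s)\qquad\text{on }[0,s_*]. \tag{19}$$
Since $z(s_*)=\ell^2U^\ell(1,\tau)=O(\ell^2)$, it follows that $a/\ell^2\le C/s_*\to0$. For $\rho\le1$ we have $|\sin\phi|/\ell\le a/(\ell^2\rho)+C$, and so $|U_\rho|\le C$ on $(0,1]$. Thus $U(\cdot,\tau)$ extends to a Lipschitz function near the origin.

Because $a>0$, (19) also gives $U\ge-C\rho$ on $(0,1]$. Therefore
$$U(0,\tau)\ge0\qquad\text{for all }\tau\in[0,\tau_0]. \tag{20}$$

**The limit solves the biharmonic heat equation on the whole plane.** On compact subsets of $\{\rho>0\}$, (13) and (14) become
$$F=\rho H_\rho\cos^2\phi+O\big(\ell^2(1+H^2)\big),\qquad F_\rho=-\rho\,U^\ell_\tau\cos\phi .$$
The error term tends to zero in $L^1$, and $\cos\phi\to1$ uniformly. Together with (18), this gives
$$H_\infty=\Delta U,\qquad\rho\,\partial_\rho H_\infty=F_\infty,\qquad\partial_\rho F_\infty=-\rho\,U_\tau\qquad(\rho>0)$$
in distributions. Hence $\Delta H_\infty=-U_\tau$ away from the origin.

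By (15) and Lemma 7, $|F_\infty|\le CB_\infty(\tau)\rho$ for $\rho\le1$. So near the origin $|\nabla H_\infty|\le CB_\infty(\tau)$, and we already know $|\nabla U|\le C$. Cutting off a test function at radius $\epsilon$ therefore produces an error $O(\epsilon)$ in the weak forms of both $\Delta U=H_\infty$ and $\Delta H_\infty=-U_\tau$. Both equations thus hold across the origin, and
$$U_\tau+\Delta^2U=0\qquad\text{on }\mathbb R^2\times(0,\tau_0).$$

**Conclusion.** The function $U_0$ is a quadratic polynomial plus a function in $C_c^\infty$, and convolution with $k_\tau$ fixes quadratic polynomials. Hence $U-k_\tau*U_0$ lies in $C([0,\tau_0];L^2(\mathbb R^2))$. It solves the biharmonic heat equation with zero initial data, so it vanishes, as the Fourier transform shows.

Both $U(\cdot,\tau_0)$ and $k_{\tau_0}*U_0$ are continuous. So (6) gives $U(0,\tau_0)<0$, contradicting (20). Therefore $T\le\tau_0\ell^4$ for all small $\ell$. With (8) and the estimates of §4.1, this proves Theorem B. ∎

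## References

* [B1] S. Blatt, *A singular example for the Willmore flow*, Analysis 29 (2009).
* [B2] S. Blatt, *A note on singularities in finite time for the constrained Willmore flow*, arXiv:1807.02025.
* [Br] R. Bryant, *A duality theorem for Willmore surfaces*, J. Differential Geom. 20 (1984).
* [DM] C. De Lellis, S. Müller, *Optimal rigidity estimates for nearly umbilical surfaces*, J. Differential Geom. 69 (2005).
* [KS1] E. Kuwert, R. Schätzle, *The Willmore flow with small initial energy*, J. Differential Geom. 57 (2001).
* [KS2] E. Kuwert, R. Schätzle, *Removability of point singularities of Willmore surfaces*, Ann. of Math. 160 (2004).
* [LY] P. Li, S.-T. Yau, *A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces*, Invent. Math. 69 (1982).
* [MBS] E. Mäder-Baumdicker, J. Seidel, *The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow*, arXiv:2506.23359.
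* [MN] F. C. Marques, A. Neves, *Min-max theory and the Willmore conjecture*, Ann. of Math. 179 (2014).
* [MS] U. F. Mayer, G. Simonett, *A numerical scheme for axisymmetric solutions of curvature-driven free boundary problems, with applications to the Willmore flow*, Interfaces Free Bound. 4 (2002).
* [MW] J. McCoy, G. Wheeler, *Finite time singularities for the locally constrained Willmore flow of surfaces*, Comm. Anal. Geom. 24 (2016).
* [R] T. Rivière, *Analysis aspects of Willmore surfaces*, Invent. Math. 174 (2008).
* [RSS] F. Rupp, C. Scharrer, M. Schlierf, *Gradient flow dynamics for cell membranes in the Canham–Helfrich model*, arXiv:2408.07493.
* [S] M. Schlierf, *Introducing spontaneous curvature to the Helfrich flow: Singularities and convergence*, arXiv:2404.12820.
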